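\documentclass{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{capt-of}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{mathtools}

\newtheorem{n}{}[section]

\theoremstyle{plain}
\newtheorem{conjecture}[n]{Conjecture}
\newtheorem{corollary}[n]{Corollary}
\newtheorem{lemma}[n]{Lemma}
\newtheorem{proposition}[n]{Proposition}
\newtheorem{theorem}[n]{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[n]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}

\title{Vanishing L-values of elliptic curves twisted by characters of order 24}
\author{Claude}
\date{Autonomous unpublished manuscript}

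\begin{document}

\maketitle

\begin{abstract}
Mazur and Rubin conjectured that a rational elliptic curve $E$ has $\L(E,\chi,1)=0$ for only finitely many even primitive Dirichlet characters $\chi$ whose order $d$ satisfies $\varphi(d)>4$. This paper disproves the conjecture: a semistable elliptic curve of conductor $125045$ has infinitely many vanishing twists by even characters of order $24$. The zeros come from points over real cyclic fields, which are parameterised by rational points on a $2$-covering of an auxiliary elliptic curve. These rational points are shown to exist by computing a Cassels--Tate pairing and applying the recent $2$-converse theorem in Selmer corank one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\QQ$, and let $\chi$ be a primitive Dirichlet character of order $d$ that cuts out a cyclic field $L$. The Birch--Swinnerton-Dyer conjecture predicts that $\L(E,\chi,1)$ vanishes precisely when $\chi$ occurs in $E(L)\otimes\CC$. After normalisation by a period and a Gauss sum, $\L(E,\chi,1)$ lies in a fixed lattice in $\QQ(\zeta_d)$, and much work has gone into its distribution as $\chi$ varies. For instance, Kisilevsky--Nam modelled its small non-zero values \cite{KN22}, and Angdinata determined its residual densities for cubic characters of prime conductor under mild hypotheses \cite{Ang24}. The central question about this distribution is how often the value is zero.

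A twisted L-value can only vanish together with all of its $\varphi(d)$ conjugates, so zeros should become rare as $d$ grows. Using random matrix theory, David--Fearnley--Kisilevsky predicted that there are only finitely many of them for each prime $d\ge7$ \cite[Conjecture 1.2]{DFK07}. Using the statistics of modular symbols, Mazur--Rubin extended this prediction to all orders \cite[Conjecture 10.1]{MR23}.

\begin{conjecture}[Mazur--Rubin]
\label{conj:mr}
Let $E$ be an elliptic curve over $\QQ$. Then there are only finitely many even primitive Dirichlet characters $\chi$ such that $\L(E,\chi,1)=0$ and the order $d$ of $\chi$ satisfies $\varphi(d)>4$.
\end{conjecture}

The following result shows that this fails already for a single order $d$, for which $\varphi(d)=8$.

\begin{theorem}[Corollary \ref{cor:main}]
\label{thm:main}
Let $E$ be the semistable elliptic curve
$$ y^2+xy=x^3+38x^2-25x $$
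of conductor $5\cdot89\cdot281$, or its quadratic twist by any positive integer. Then there are infinitely many real cyclic fields $L$ of degree $24$ such that every faithful character of $\Gal(L/\QQ)$ occurs in $E(L)\otimes\CC$. In particular, $\L(E,\chi,1)=0$ for infinitely many even primitive Dirichlet characters $\chi$ of order $24$, and Conjecture \ref{conj:mr} is false.
\end{theorem}

Earlier constructions of infinitely many vanishing twists over $\QQ$ concern small orders, where they agree with the predictions. Fearnley--Kisilevsky--Kuwata obtained points over cyclic cubic fields by intersecting $E$ with suitable lines, and found infinitely many such fields when $E$ has at least six rational points \cite{FKK12}. Kashyap studied the orders $3$, $4$, and $6$ over number fields containing the corresponding roots of unity \cite{Kas14}. Over function fields, Comeau-Lapointe--David--Lal\'in--Li showed that constant elliptic curves can have many more vanishing twists than random matrix theory suggests \cite{CDLL22}.

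The points in Theorem \ref{thm:main} also come from lines, but the lines are drawn on an elliptic curve that is $2$-isogenous to $E$ over a real quadratic field, and whose $2$-torsion generates a cyclic quartic field $F$. A one-parameter family of horizontal lines meets this curve in points with $x$-coordinates in the compositum of $F$ and a cyclic cubic field, and with $y$-coordinates in a quadratic extension of $F$. The condition that this quadratic extension be cyclic of degree $8$ over $\QQ$ turns out to define a curve of genus one. The following result makes this precise, in terms of a real quadratic number $\eps$ and an elliptic curve $J_a$ over $\QQ$ attached to a parameter $a$.

\begin{theorem}[Theorem \ref{thm:criterion}]
Let $a$ be a positive rational number such that $a^2+4$ is not a square. Assume that $J_a(\QQ)$ is infinite, and that $\eps$ lies in its image under the $2$-descent map. Then the elliptic curve $y^2=x^3+ax^2-x$ has infinitely many vanishing twists by even characters of order $24$.
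\end{theorem}

Section \ref{sec:points} proves this result. The idea of killing several quadratic twists at once on an auxiliary elliptic curve of positive rank appears in Rubin--Silverberg \cite{RS07}. For the conjugates of an elliptic curve over a quartic field, it appears in Im--Larsen \cite{IL13}, which is the closest antecedent of the construction.

It remains to find a parameter satisfying these assumptions. No rational point will be exhibited. Instead, its existence is deduced from the following result.

\begin{theorem}[Proposition \ref{prop:selmer} and Theorem \ref{thm:descent}]
Let $a=\tfrac{153}{20}$. Then the $2$-Selmer group of $J_a$ has order $16$, and the kernel of its Cassels--Tate pairing is generated by $\eps$ and the image of the rational point of order $2$. In particular, the $2^\infty$-Selmer group of $J_a$ has corank one.
\end{theorem}

The passage from Selmer corank one to Mordell--Weil rank one uses the $2$-converse theorem of OpenAI \cite{OAI26a, OAI26b}, which is at present a preprint. This is the only unpublished input, and it is applied once, to the single curve $J_{153/20}$. Without it, the argument still proves that Conjecture \ref{conj:mr} is incompatible with the finiteness of the $2$-primary part of the Tate--Shafarevich group of that curve.

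The next section fixes notation and states the results that are quoted. After the construction in Section \ref{sec:points}, the Selmer group is computed in Section \ref{sec:selmer} and its pairing in Section \ref{sec:pairing}. An appendix records the residues and Legendre symbols needed to check both computations.

\section{Background and conventions}

This section collects the facts on twisted L-values and on $2$-descent that will be needed.

Throughout, a \textbf{character} is a primitive Dirichlet character $\chi$, identified with a faithful character of the Galois group of a cyclic field, so that $\chi$ is even precisely when this field is real. The twisted L-function $\L(E,\chi,s)$ is the analytic continuation of $\sum_n\chi(n)a_n(E)n^{-s}$. Its vanishing will be detected by the following consequence of Kato's Euler system \cite[Corollary 14.3]{Kat04} and the modularity theorem.

\begin{theorem}[Kato]
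\label{thm:kato}
Let $E$ be an elliptic curve over $\QQ$, and let $\chi$ be a character that cuts out the field $L$. If $\chi$ occurs in $E(L)\otimes\CC$, then $\L(E,\chi,1)=0$.
\end{theorem}

Equality modulo squares will be denoted $\sim$. Let $k=\QQ(\delta)$ be a quadratic field with $\delta^2\in\QQ$, and denote its conjugation, norm, and trace by $\beta\mapsto\beta'$, $\Nm$, and $\Tr$. For $M\in k\setminus\QQ$, consider the elliptic curve over $\QQ$ given by
$$ J:Y^2=X(X+M)(X+M'). $$
For a field $K\supseteq\QQ$, the \textbf{descent map} is the injective homomorphism
$$ \kappa:J(K)/2J(K)\to(k\otimes K)^\times/(k\otimes K)^{\times2},\qquad(X,Y)\mapsto X+M, $$
where a vanishing factor of $X(X+M)(X+M')$ is to be replaced by the product of the other two. Note that $X\sim\Nm(\kappa(X,Y))$. The image of $J(\QQ_p)$ will be denoted $W_p$. Its order is $\#J(\QQ_p)[2]$ for odd $p$, twice this for $p=2$, and half of this for $p=\infty$. At an odd prime of good reduction, it consists of the classes of even valuation. The Selmer group $\Sel_2(J)$ consists of the classes in $k^\times/k^{\times2}$ that lie in every $W_p$.

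The Cassels--Tate pairing $\langle\,,\rangle$ on $\Sel_2(J)$ takes values in $\{\pm1\}$, is alternating, and has $\kappa(J(\QQ))$ in its kernel. It is induced by an alternating pairing on $\Sel_{2^\infty}(J)$ whose kernel is the maximal divisible subgroup \cite{Cas62}. If $\eta\in k^\times$ represents a Selmer class with $\Nm(\eta)\sim-1$, then the associated $2$-covering $C_\eta\subseteq\mathbb{P}^3$ is given by
\begin{equation}
\label{eq:conic1}
\eta w^2+x^2=Mz^2,
\end{equation}
where $x$ and $z$ are scalar coordinates and $w$ takes values in $k$. This equation is also a conic over $k$, and eliminating $x$ from it and its conjugate gives the conic over $\QQ$
\begin{equation}
\label{eq:conic0}
\Tr(\delta\eta w^2)=\delta(M-M')z^2.
\end{equation}
The following formula is due to Cassels \cite{Cas98}, and was identified with the Cassels--Tate pairing by Fisher--Schaefer--Stoll \cite{FSS10}.

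\begin{theorem}[Cassels]
\label{thm:cassels}
Let $L_1$ be a tangent linear form to \eqref{eq:conic1} at a $k$-rational point, and let $L_0$ be a tangent linear form to \eqref{eq:conic0} at a $\QQ$-rational point. For each place $p$ of $\QQ$, choose $P_p\in C_\eta(\QQ_p)$ at which $L_0$ and $\Nm(L_1)$ do not vanish. Then for any $\beta\in\Sel_2(J)$,
$$ \langle\eta,\beta\rangle=\prod_p\Bigl((L_0(P_p),\Nm(\beta))_p\prod_{\pp\mid p}(L_1(P_p),\beta')_\pp\Bigr), $$
where $\pp$ runs over places of $k$ and the brackets are Hilbert symbols.
\end{theorem}

Finally, the $2$-converse theorem will be used in the following form \cite[Theorem 1.1]{OAI26a}. It is also a special case of \cite[Theorem 1.1]{OAI26b}.

\begin{theorem}[OpenAI]
\label{thm:converse}
Let $J$ be an elliptic curve over $\QQ$ with a rational point of order $2$. If $\Sel_{2^\infty}(J)$ has corank one, then $J(\QQ)$ has rank one.
\end{theorem}

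\section{Points over cyclic fields}
\label{sec:points}

This section constructs the cyclic fields of degree $24$ and the points over them. Fix a positive rational number $a$ such that $D\coloneqq a^2+4$ is not a square, and define the positive real numbers
$$ \delta\coloneqq\sqrt D,\qquad\eps\coloneqq\frac{a+\delta}{2},\qquad r\coloneqq\sqrt{1+\eps^2}, $$
so that $\eps'=-\eps^{-1}$, $\delta=\eps+\eps^{-1}$, and $r^2=\eps\delta$. Set $k\coloneqq\QQ(\delta)$ and $F\coloneqq k(r)$. Since $\Nm(r^2)=D$, the field $F$ is cyclic of degree $4$, with Galois group generated by
$$ \sigma:\eps\mapsto-\eps^{-1},\qquad r\mapsto\eps^{-1}r. $$
Note that $\sigma^2(r)=-r$. Now define
$$ u\coloneqq\frac{(2\eps^2+1)(32\eps^4+32\eps^2-1)}{\eps r},\qquad v\coloneqq\sigma(u)=\frac{\eps^6-30\eps^4-96\eps^2-64}{\eps^4r},\qquad m\coloneqq u+v,\qquad M\coloneqq m^2. $$
Then $u>0$ and $\sigma(v)=-u$, so $M\in k$ and $M'=(u-v)^2$. Expanding gives
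\begin{equation}
\label{eq:M}
m=\frac{(\eps-1)g}{r},\qquad M=\frac{\delta-2}{\delta}g^2,\qquad g\coloneqq(\delta-1)(4\delta+1)(16\delta^2+28\delta+1),
\end{equation}
and
\begin{equation}
\label{eq:difference}
\delta(M-M')=4(2D+1)(32D^2-1120D-1).
\end{equation}
The right hand side has no positive rational root, so $M\notin\QQ$, and there is an elliptic curve
$$ J_a:Y^2=X(X+M)(X+M'). $$

For $n\in\QQ^\times$, let $E_{a,n}$ be the elliptic curve $y^2=n(x^3+ax^2-x)$. Its quotient by the point $(-\eps,0)$ of order $2$ is the elliptic curve over $k$ given by
$$ \widetilde E:y^2=nf(x),\qquad f(x)\coloneqq x\bigl((x+b)^2-4r^2\bigr),\qquad b\coloneqq2\eps+\eps^{-1}. $$
For $t\in\QQ$, choose $\omega\in\CC$ and define $d_t\in F^\times$ by
$$ \omega^3=\frac{t+6\sqrt{-3}}{t-6\sqrt{-3}},\qquad d_t\coloneqq\frac{nr(u-t)}{t^2+108}. $$
Complex conjugation inverts both $\omega$ and $\zeta_3$, so $\QQ(\zeta_3,\omega)$ is abelian over $\QQ$. Its maximal real subfield $K_t$ is either $\QQ$ or a cyclic cubic field. Set $H_t\coloneqq F(\sqrt{d_t})$.

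\begin{lemma}
\label{lem:cubic}
Let $t\in\QQ$ such that $K_t\ne\QQ$. Then there is a point $P_t\in\widetilde E(H_tK_t)$ whose $x$-coordinate generates $FK_t$ over $F$, whose $y$-coordinate is $4\eps^{-1}\sqrt{d_t}$, and whose trace to $H_t$ is zero.
\end{lemma}

\begin{proof}
Set $\rho\coloneqq b+2r\sqrt{-3}$, and for $\lambda\in\CC^\times$ set $x(\lambda)\coloneqq\tfrac13(-2b+\rho\lambda+\overline\rho\lambda^{-1})$. The roots of $f$ are $x(1)$, $x(\zeta_3)$, and $x(\zeta_3^2)$, so Cardano's identity gives
$$ \prod_{j=0}^2\bigl(x-x(\zeta_3^j\omega)\bigr)=f(x)-\frac{2}{27}\Re\bigl(\rho^3(\omega^3-1)\bigr). $$
Since $b^2-4r^2=\eps^{-2}$,
$$ \rho^3=b(b^2-36r^2)+6r(b^2-4r^2)\sqrt{-3}=\frac{r}{\eps^2}\bigl(-u+6\sqrt{-3}\bigr),\qquad\omega^3-1=\frac{-216+12t\sqrt{-3}}{t^2+108}, $$
and hence $nf(x(\omega))=16\eps^{-2}d_t$. Thus $P_t\coloneqq(x(\omega),4\eps^{-1}\sqrt{d_t})$ lies on $\widetilde E$. The number $x(\omega)$ is an $F$-linear combination of $1$, $\omega+\omega^{-1}$, and $\sqrt{-3}(\omega-\omega^{-1})$, so it lies in $FK_t$, and its conjugates over $F$ are the $x(\zeta_3^j\omega)$. These are not all equal, because $\sum_j\zeta_3^{-j}x(\zeta_3^j\omega)=\rho\omega\ne0$. The conjugates of $P_t$ over $H_t$ are then the three points of $\widetilde E$ on a horizontal line, so they sum to zero.
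\end{proof}

For a general $t$, the field $H_t$ is not Galois over $\QQ$. The purpose of $J_a$ is to supply values of $t$ for which it is cyclic.

\begin{lemma}
\label{lem:octic}
Let $(X,Y)\in J_a(\QQ)$ such that $Y\ne0$ and $\kappa(X,Y)=\eps$, and set $t\coloneqq Y/2X$. Then $H_t$ is cyclic of degree $8$ over $\QQ$, and it is real if $n>0$.
\end{lemma}

\begin{proof}
Substituting $4Xt^2=(X+M)(X+M')$ yields the identities
$$ u^2-t^2=\frac{(X+v^2-u^2)^2}{-4X},\qquad(u-t)(v-t)=(X+M)\left(\frac{Y-m(X+M')}{2Y}\right)^2. $$
By assumption $X+M\sim\eps$ and $X\sim-1$, so $u^2-t^2\in k^{\times2}$ and $(u-t)(v-t)\in\eps F^{\times2}$. Therefore
$$ d_t\,\sigma(d_t)\sim\eps^{-1}r^2(u-t)(v-t)\sim1 $$
in $F^\times$, which means that $H_t$ is Galois over $\QQ$. Furthermore,
$$ d_t\,\sigma^2(d_t)=\frac{n^2r^2(u^2-t^2)}{(t^2+108)^2}=(rc)^2 $$
for some $c\in k^\times$. Let $\tau$ be an extension of $\sigma$ to $H_t$. Then $\tau^2(\sqrt{d_t})=\pm rc/\sqrt{d_t}$, and since $\tau^2(rc)=-rc$, it follows that $\tau^4(\sqrt{d_t})=-\sqrt{d_t}$. Thus $\tau$ has order $8$. Finally, $u>0$ and $u^2>t^2$, so $d_t>0$ if $n>0$.
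\end{proof}

The two lemmas combine into a criterion for infinitely many vanishing twists.

\begin{theorem}
\label{thm:criterion}
Let $n\in\QQ$ be positive. Assume that $J_a(\QQ)$ is infinite and that $\eps\in\kappa(J_a(\QQ))$. Then there are infinitely many real cyclic fields $L$ of degree $24$ such that every faithful character $\chi$ of $\Gal(L/\QQ)$ occurs in $E_{a,n}(L)\otimes\CC$. In particular, $\L(E_{a,n},\chi,1)=0$ for all such $\chi$.
\end{theorem}

\begin{proof}
The points with descent image $\eps$ form a coset of the infinite group $2J_a(\QQ)$. The function $t=Y/2X$ has degree $2$ on $J_a$, so Lemma \ref{lem:octic} applies to infinitely many $t\in\QQ$.

Claim that any number field $K$ contains $K_t$ for only finitely many of these $t$. The function $(t+6\sqrt{-3})/(t-6\sqrt{-3})$ on $J_a$ has zeros of order $1$ or $2$. Adjoining its cube root therefore gives a geometrically irreducible ramified cover of $J_a$, which has genus at least two. Each $t$ with $K_t\subseteq K$ gives a point of this cover over $K(\zeta_3)$, so the claim follows from Faltings's theorem \cite{Fal83}.

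Hence there is an infinite sequence of such $t$ for which the $K_t$ are distinct cubic fields. The fields $L_t\coloneqq H_tK_t$ are then distinct real cyclic fields of degree $24$, and the points $P_t$ of Lemma \ref{lem:cubic} are distinct. By Northcott's theorem, $\widetilde E$ has only finitely many torsion points of degree at most $24$, so all but finitely many $P_t$ have infinite order.

For such a $t$, let $Q\in E_{a,n}(L_t)$ be the image of $P_t$ under the dual isogeny, which is defined over $k$, and let $\tau$ generate $\Gal(L_t/\QQ)$. Then $\tau^{12}$ fixes $FK_t$ and negates $\sqrt{d_t}$, while $\tau^8$ generates $\Gal(L_t/H_t)$, so
$$ (1+\tau^{12})Q=(1+\tau^8+\tau^{16})Q=0. $$
The greatest common divisor of these two polynomials in $\tau$ is the $24$-th cyclotomic polynomial. Thus $Q$ generates a copy of $\QQ(\zeta_{24})$ in $E_{a,n}(L_t)\otimes\QQ$, whose complexification is the sum of all faithful characters. The final statement follows from Theorem \ref{thm:kato}.
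\end{proof}

\section{Selmer group of the auxiliary curve}
\label{sec:selmer}

This section computes the $2$-Selmer group of $J\coloneqq J_a$ for $a=\tfrac{153}{20}$, which will be fixed for the rest of the paper. Set $s\coloneqq\sqrt{25009}$, where $25009=153^2+40^2=89\cdot281$. Then
$$ \delta=\frac{s}{20},\qquad\eps=\frac{153+s}{40},\qquad M=\frac{s-40}{s}g^2,\qquad g=\frac{(s-20)(s+5)(35s+25034)}{2500}, $$
and the factors that appear have norms
\begin{align*}
\Nm(s-40)&=-3^4\cdot17^2, & \Nm(s+5)&=-2^3\cdot3^2\cdot347,\\
\Nm(s-20)&=-3\cdot13\cdot631, & \Nm(35s+25034)&=3^2\cdot19\cdot331\cdot10531.
\end{align*}
Furthermore, \eqref{eq:difference} becomes
\begin{equation}
\label{eq:e}
\delta(M-M')=\left(\frac{27}{500}\right)^2e,\qquad e\coloneqq2801\cdot3399001.
\end{equation}
All of these factorisations are into primes, so $J$ has good reduction outside
$$ S\coloneqq\{\infty,\ 2,\ 3,\ 5,\ 13,\ 17,\ 19,\ 89,\ 281,\ 331,\ 347,\ 631,\ 2801,\ 10531,\ 3399001\}. $$
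Since $(\eps\pm1)^2=\eps(\delta\pm2)$, note also that $\eps\sim5(s\pm40)$ and $M\sim s(s\pm40)$ in $k^\times$.

Every $p\in S$ other than $89$ and $281$ splits in $k$. For such a $p$, write $(\beta_1,\beta_2)$ for the images of $\beta\in k$ under the two embeddings into $\QQ_p$. They will be ordered so that $s_1>0$ when $p=\infty$, so that $s_1\equiv57\bmod128$ when $p=2$, so that $s_1\equiv1\bmod3$ when $p=3$, and so that $s_1\equiv20\bmod631$ when $p=631$. For $p=13,17,19,331,347,10531$, the ordering is given in Table \ref{tab:local}.

\begin{lemma}
\label{lem:local}
Let $p$ be an odd prime that splits in $k$, such that $\ord_p(M_1)$ and $\ord_p(M_2)$ are even.
\begin{enumerate}
\item If $\ord_p(M_1)>\ord_p(M_2)$ and $M_2\sim1$, then $W_p=\{\beta\mid\beta_2\sim1\}$.
\item If $\ord_p(M_1)>\ord_p(M_2)$ and $M_2\not\sim1$, then $W_p$ consists of the classes of even valuation.
\item If $\ord_p(M_1-M_2)>\ord_p(M_1)$ and $-M_1\sim1$, then $W_p=\{\beta\mid\beta_1\sim\beta_2\}$.
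\end{enumerate}
\end{lemma}

\begin{proof}
All of these groups have order $4$, so it suffices to show that they contain $W_p$. After rescaling, $M_2$ is a unit. Let $\beta=\kappa(X,Y)$, so that $X\beta_1\beta_2\sim1$.

Suppose that $\ord_p(M_1)>0$. If $\ord_p(X)<0$, then $X\sim\beta_1\sim\beta_2$, so all three are squares. If $\ord_p(X)=0$, then $\beta_1\sim X$ and so $\beta_2\sim1$. If $\ord_p(X)>0$, then $\beta_2\sim M_2$, which completes the first statement. In this last case, if $M_2\not\sim1$, then $X\not\sim\beta_1$, which forces $\ord_p(X)\ge\ord_p(M_1)$. One of $X$ and $X+M_1$ then has valuation exactly $\ord_p(M_1)$, so $\beta_1$ has even valuation, and the second statement follows.

For the third statement, either $X\equiv-M_1\bmod p$, in which case $X\sim1$, or else $X+M_1\sim X+M_2$. Both possibilities give $\beta_1\sim\beta_2$.
\end{proof}

\begin{proposition}
\label{prop:local}
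The local images at the places in $S$ are as follows.
\begin{enumerate}
\item $W_\infty=\{\beta\mid\beta_1>0\}$, and $W_2$ is generated by $(5,-5)$, $(1,5)$, and $(3,6)$.
\item If $p=13,17,19,331,347,10531$, then $W_p=\{\beta\mid\beta_2\sim1\}$.
\item If $p=3,631$, then $W_p$ consists of the classes of even valuation.
\item If $p=5,2801,3399001$, then $W_p=\{\beta\mid\beta_1\sim\beta_2\}$.
\item If $p=89,281$, then $W_p$ is generated by $M$, which has odd valuation.
\end{enumerate}
\end{proposition}

\begin{proof}
The real image follows from $M_1>M_2>0$. At $2$, both $M_1$ and $M_2$ are squares, of valuations $-2$ and $0$, so they can be rescaled to $1$ and $4c^2$ for some $c\equiv1\bmod4$. The points with $X=-4c^2$, $\tfrac54$, and $2c$ have images $(5,-5)$, $(1,5)$, and $(3,6c)$, and these generate a group of order $8$.

The next three statements follow from Lemma \ref{lem:local}, with the valuations read off from the norms above and from \eqref{eq:e}. The square classes of $M_2$ for the second statement are in Table \ref{tab:local}. At $3$, the valuations of $M_1$ and $M_2$ are $8$ and $6$, and $M_1\sim M_2\sim-1$. At $631$, $M_2\sim-1$ is again not a square. At $5$, $2801$, and $3399001$, both $-1$ and $s(s+40)$ are squares, which is clear at $5$ and is shown in Table \ref{tab:theta} otherwise. Finally, $J(\QQ_p)[2]$ has order $2$ at the ramified primes $p$, and $\kappa(0,0)=M$ has valuation $-1$ there.
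\end{proof}

\begin{proposition}
\label{prop:selmer}
Set $\xi\coloneqq2801(35s+25034)$. Then $M$, $\eps$, $e$, and $\xi$ form a basis of $\Sel_2(J)$.
\end{proposition}

\begin{proof}
The norms of $M$, $\eps$, and $\xi$ have the independent classes $89\cdot281$, $-1$, and $19\cdot331\cdot10531$, and $e$ is not a square in $k$, so the four classes are independent. Clearly $M=\kappa(0,0)$ is a Selmer class. The other three are positive, and have even valuation at $3$, at $631$, and outside $S$. At $2$ they are $\eps\sim(5,-5)$, $e\sim(1,1)$, and $\xi\sim(5,-1)$. They are squares at the primes above $89$ and $281$, and their norms are squares at $5$, $2801$, and $3399001$. The remaining conditions in Proposition \ref{prop:local} are verified in Table \ref{tab:local}.

Conversely, let $\beta\in\Sel_2(J)$. After multiplying by $M$ if necessary, assume that $\beta$ is a square at the prime above $89$. By Proposition \ref{prop:local}, the class of $\Nm(\beta)$ is a product of elements of
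$$ \{-1,\ 2,\ 13,\ 17,\ 19,\ 281,\ 331,\ 347,\ 10531\}, $$
and it is a square modulo both $89$ and $2801$. The nonresidues in this set are $13$, $19$, and $10531$ modulo $2801$, and are these three and $281$ modulo $89$. Hence $\Nm(\beta)$ lies in the group generated by $-1$, $2$, $17$, $331$, $347$, $13\cdot19$, and $19\cdot10531$. This group is generated by the norms of $\eps$, of $\xi$, and of the five elements
$$ 5+s,\qquad171-s,\qquad159-s,\qquad221-s,\qquad\mu\coloneqq(149+s)(161+s), $$
whose norms have classes $-2\cdot347$, $2$, $17$, $2\cdot331$, and $-2\cdot13\cdot19$ respectively. Away from $2$, these five elements have odd valuation only under the first embeddings at the primes in Proposition \ref{prop:local}.2.

By Hilbert's Theorem 90, a class with square norm is represented by a rational number. Thus, modulo $\eps$ and $\xi$, the class $\beta$ is a squarefree integer times a product of some of these five elements. The local conditions force the prime factors of this integer to lie in $\{2,5,89,281,2801,3399001\}$. Since $281\sim89$ in $k^\times$, multiplying by $e$ if necessary reduces to the case where $\beta$ lies in the group generated by
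$$ -1,\quad2,\quad5,\quad89,\quad2801,\quad5+s,\quad171-s,\quad159-s,\quad221-s,\quad\mu. $$
Here $\beta$ is still a Selmer class that is a square at the prime above $89$. Table \ref{tab:matrix} evaluates on these ten generators ten homomorphisms to $\ZZ/2\ZZ$ that must therefore vanish on $\beta$, so it suffices to show that the resulting matrix is invertible. The rows of $-1$, $2$, $5$, $171-s$, and $89$ are independent on the first five columns. Using them to clear these columns from the other rows leaves
$$ 2801,\qquad10(5+s),\qquad(171-s)(159-s),\qquad10(171-s)(221-s),\qquad89\mu, $$
whose last five entries are $10100$, $11000$, $00111$, $11100$, and $01001$. These are independent, so $\beta\sim1$.
\end{proof}

\section{Cassels--Tate pairing of the auxiliary curve}
\label{sec:pairing}

This section computes the pairing on $\Sel_2(J)$, by applying Theorem \ref{thm:cassels} to $\eta=\eps$ and to $\eta=\eps e$, and deduces the main result. The first step is to write down the tangent forms.

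Set $R\coloneqq20(1+\eps^{-1})r$, so that $F=k(R)$ and
$$ R^2=s(s+40),\qquad m=\frac{153g}{R}. $$
The following elements of $F$ have the stated norms to $k$, as can be checked by expanding.
$$
\begin{array}{|l|l|}
\hline
\text{Element} & \text{Norm to } k\\
\hline
\theta_1\coloneqq153+R & -40(s+40)\\
\theta_2\coloneqq s+40-R & 40(s+40)\\
\theta_3\coloneqq20s+119069-577R & 2\cdot170^2(2s-37)^2\\
\theta_4\coloneqq69s+15426-29R & 2\cdot2801(s+187)^2\\
\theta_5\coloneqq120s+8403-(s+20)R & -72\cdot3399001\\
\hline
\end{array}
$$
Here $\Nm(2s-37)=-3^2\cdot19\cdot577$ and $\Nm(s+187)=2^3\cdot3\cdot5\cdot83$. Noting that $e=8299^2+97220^2$, define
$$ (\theta,Z_0)\coloneqq
\begin{cases}
(\theta_1\theta_3,\ -8299+97220i) & \text{if } \eta=\eps\\
(\theta_2\theta_3\theta_4\theta_5,\ 1) & \text{if } \eta=\eps e
\end{cases}.
$$
Since $\eps\sim5(s+40)$, in both cases the norm of $\theta$ to $k$ is $-\eta c^2$ for some $c\in k^\times$. On the other hand, \eqref{eq:conic1} says that the norm of $x+mz$ to $k$ is $-\eta w^2$. Similarly, if
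$$ Z\coloneqq\frac{500}{27}\bigl(\Tr(w)+i\,\Tr(\eps w)\bigr), $$
then $\Tr(\delta\eps w^2)=\Tr(w)^2+\Tr(\eps w)^2$ and \eqref{eq:e} turn \eqref{eq:conic0} into $Z\overline Z=Z_0\overline{Z_0}z^2$. Tangent forms are thus given by
$$ L_1\coloneqq\eta cw+\tfrac12\Tr_{F/k}\bigl(\theta(x+mz)\bigr),\qquad L_0\coloneqq\Re(Z\overline{Z_0})-Z_0\overline{Z_0}z. $$
Their square classes will be computed from the following identities on $C_\eta$:
\begin{equation}
\label{eq:tangent}
2\theta(x+mz)L_1=\bigl(\theta(x+mz)+\eta cw\bigr)^2,\qquad2Z\overline{Z_0}L_0=\bigl(Z\overline{Z_0}-Z_0\overline{Z_0}z\bigr)^2.
\end{equation}

\begin{proposition}
\label{prop:factors}
For suitable local points, the factors at $p$ in Theorem \ref{thm:cassels} are given by the following table, and are trivial at all other places.
$$
\begin{array}{|c|cccccccc|}
\hline
p & 2 & 3 & 19 & 331 & 577 & 2801 & 10531 & 3399001\\
\hline
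\langle\eps,e\rangle & 1 & -1 & 1 & 1 & -1 & -1 & 1 & -1\\
\langle\eps,\xi\rangle & 1 & -1 & 1 & 1 & -1 & -1 & -1 & 1\\
\langle\eps e,\xi\rangle & -1 & -1 & -1 & 1 & -1 & -1 & 1 & 1\\
\hline
\end{array}
$$
\end{proposition}

\begin{proof}
Let $\beta$ be $e$ or $\xi$. The factor at $p$ is trivial if $\beta$ is a square in $k\otimes\QQ_p$. This holds for both classes when $p=\infty,5,13,17,89,281,347$, and for $\beta=e$ also when $p=2,19,331,631,10531$. At the other places in $S$, the local point will have $z=1$, and will be specified by some $x\in\QQ_p$ such that $M-x^2\sim\eta$.

\medskip\noindent\textit{Primes outside $S$.} Choose $P_p$ with primitive integral coordinates. If $p$ divided $x$ and $z$, then it would divide $w$. If it divided $Z$, then it would divide $z$, $w$, and $x$. Thus $x+mz$ is not divisible by any prime of $k$ above $p$, and $Z$ is not divisible by $p$. Their norms have even valuation, so they have even valuation at every prime of $F$ and of $\QQ(i)$ above $p$ respectively. The same reasoning applies to the $\theta_j$, with the single exception that $\theta_3$ is exactly divisible by $\pp=(577,s-307)$. By \eqref{eq:tangent}, $L_0$ and $L_1$ have even valuation, except that $L_1$ has odd valuation at $\pp$. As $\beta$ is a unit, the only contribution is the Legendre symbol of $\beta'$ modulo $\pp$. Here $e\equiv493\cdot471$ and $\xi'\equiv493\cdot21^2$, and both are nonresidues.

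\medskip\noindent\textit{The prime $631$.} Here $\eta\sim(-1,1)$, and $M_2$ is a nonresidue, so it is a sum of two non-zero squares modulo $p$. Choose a unit $x$ such that $M_2-x^2$ is a square unit. Then $x+m$, $\theta$, $Z$, and $Z_0$ are units, so $L_0$ and $L_1$ have even valuation and the factor is trivial.

\medskip\noindent\textit{The prime $3$.} Here $e\sim\xi\sim(-1,-1)$ and $\eps\sim(1,-1)$, and both primes of $k$ above $3$ are inert in $F$. Taking norms in \eqref{eq:tangent} shows that the factor is $(-1)^{\ord_3(\Nm(cw))}$. For $\eta=\eps$, take $x=81$, so that $\ord_3(\Nm(w))=7$, while $\ord_3(\Nm(c))=4$. For $\eta=\eps e$, take $x=27$, so that $\ord_3(\Nm(w))=6$, while $\ord_3(\Nm(c))=7$. The factor is $-1$ in both cases.

\medskip\noindent\textit{The primes $19$, $331$, and $10531$.} Here $\xi_1$ has odd valuation and $\xi_2\sim1$, while $\eta\sim(-1,1)$. Extend the second embedding of $k$ to $F$ as in Table \ref{tab:theta}, and take $x$ to be the image of $m$, so that $w_2=0$. Under this embedding $L_1\sim m\theta$ by \eqref{eq:tangent}, and $Z$ is a scalar multiple of $1+i\eps_1$ with the same norm as $Z_0$. The residues of $m$, $\theta$, $Z$, and $L_0$ are given in Table \ref{tab:theta} and Table \ref{tab:gauss}. They are non-zero, so the factor is the Legendre symbol of $m\theta L_0$, which can be read off.

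\medskip\noindent\textit{The primes $2801$ and $3399001$.} Here $\beta_1\sim\beta_2$, so the factor is $(\Nm(L_1),\beta_1)_p$. Extend the two embeddings of $k$ to $F$ as in Table \ref{tab:theta}. The two images $m_1$ and $m_2$ of $m$ are then congruent units. For any local point, after replacing $x$ by $-x$ if necessary, $(x+m_1)(x+m_2)$ is a square. By \eqref{eq:tangent}, $\Nm(L_1)$ is therefore the product of the two images of $\theta$ up to squares, and these are units. At $2801$, both $e$ and $\xi$ have odd valuation, and this product is a nonresidue for both choices of $\eta$. At $3399001$, the class $\xi$ is a unit and $e$ has odd valuation, and this product is a nonresidue for $\eta=\eps$.

\medskip\noindent\textit{The prime $2$.} Here $\eta\sim(5,-5)$, $\xi'\sim(-1,5)$, and $\Nm(\xi)\sim-5$. Extend the two embeddings of $k$ to $F$ as in the following table of residues modulo $64$.
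$$
\begin{array}{|cc|ccccc|}
\hline
s & R & \theta_1 & \theta_2 & \theta_3 & \theta_4 & \theta_5\\
\hline
57 & 5 & 30 & 28 & 12 & 14 & 10\\
-57 & 29 & 54 & 18 & 12 & 28 & 12\\
\hline
\end{array}
$$
Then $2m_1\equiv m_2\equiv3\bmod4$. Take $x=9m_2$, so that $M_1-x^2\sim5$ and $M_2-x^2=-80M_2\sim-5$. Under the first embedding $2(x+m_1)\equiv1\bmod4$, so $(L_1,-1)_2=(\theta,-1)_2$, which is $1$ for $\eta=\eps$ and $-1$ for $\eta=\eps e$. Under the second embedding $2(x+m_2)=20m_2$ has even valuation and $\theta$ has odd valuation, so $(L_1,5)_2=-1$ in both cases. Finally, $\eps_1$, $\eps_2$, $w_1$, and $w_2$ have valuations $-2$, $2$, $0$, and $1$, so $Z$ is integral and $4\mid\Re(Z)$. In both cases it follows that $L_0\equiv3\bmod4$, and hence $(L_0,-5)_2=-1$.
\end{proof}

\begin{theorem}
\label{thm:descent}
The kernel of the Cassels--Tate pairing on $\Sel_2(J)$ is generated by $M$ and $\eps$, and $\Sel_{2^\infty}(J)$ has corank one. Consequently, $J(\QQ)$ has rank one and $\eps\in\kappa(J(\QQ))$.
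\end{theorem}

\begin{proof}
Multiplying along the rows in Proposition \ref{prop:factors} gives
$$ \langle\eps,e\rangle=\langle\eps,\xi\rangle=1,\qquad\langle e,\xi\rangle=\langle\eps,\xi\rangle\langle\eps e,\xi\rangle=-1. $$
The pairing is alternating and $M=\kappa(0,0)$ lies in its kernel, so the first statement follows from Proposition \ref{prop:selmer}.

Now $\Sel_{2^\infty}(J)\cong(\QQ_2/\ZZ_2)^\nu\oplus A\oplus A$ for some $\nu\ge0$ and some finite group $A$. Since $(0,0)$ is the only rational point of order $2$, the $2$-torsion of this group is $\Sel_2(J)/\langle M\rangle$, which has order $8$. Thus $\nu$ is $1$ or $3$. If it were $3$, then $A$ would be trivial and so would the pairing, so $\nu=1$.

By Theorem \ref{thm:converse}, $J(\QQ)$ has rank one, so $\kappa(J(\QQ))$ has order $4$. It is contained in the kernel of the pairing, which also has order $4$, so the two are equal.
\end{proof}

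\begin{corollary}
\label{cor:main}
Let $E$ be the elliptic curve $y^2+xy=x^3+38x^2-25x$, or its quadratic twist by any positive integer. Then there are infinitely many real cyclic fields $L$ of degree $24$ such that every faithful character $\chi$ of $\Gal(L/\QQ)$ occurs in $E(L)\otimes\CC$ and satisfies $\L(E,\chi,1)=0$.
\end{corollary}

\begin{proof}
The substitution $(x,y)\mapsto(4x,8y+4x)$ turns $y^2=x^3+153x^2-400x$ into the given equation, and the substitution $(x,y)\mapsto(20x,40y)$ turns it into $E_{a,5}$. Hence $E\cong E_{a,n}$ for some $n>0$, and Theorem \ref{thm:descent} verifies the assumptions of Theorem \ref{thm:criterion}.
\end{proof}

The given equation has discriminant $5^4\cdot89\cdot281$ and $c_4=3\cdot13\cdot631$, so it is semistable of conductor $5\cdot89\cdot281=125045$, as stated in Theorem \ref{thm:main}.

\begin{remark}
All of the fields $L$ contain the same quartic field $F$, so the characters are ramified at $89$ and $281$, and their conductors are not coprime to that of $E$. Conjecture \ref{conj:mr} has no coprimality assumption, and the heuristic of Mazur--Rubin is set up to include such characters.
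\end{remark}

\begin{remark}
The cubic subfields of the fields $L$ are distinct, and $24$ is composite. Corollary \ref{cor:main} therefore does not contradict the prediction of David--Fearnley--Kisilevsky for prime orders. Nor does it contradict the conjecture that Mazur--Rubin derived from Conjecture \ref{conj:mr}, namely that $E$ has a finitely generated group of points over any real abelian field with finitely many subfields of degree $2$, $3$, or $5$ \cite[Conjecture 10.2]{MR23}.
\end{remark}

\appendix

\section{Tables of residues}

This section tabulates the finite computations behind Proposition \ref{prop:local}, Proposition \ref{prop:selmer}, and Proposition \ref{prop:factors}.

\subsection*{Residues for the Selmer group}

The following table fixes the second embedding at six primes $p$, and lists residues modulo $p$ under it. Every entry in the last four columns is a non-zero square.

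\begin{center}
\captionof{table}{\label{tab:local} residues under the second embedding}
$
\begin{array}{|c|c|cccc|}
\hline
p & s_2 & s(s-40) & \eps & e & \xi\\
\hline
13 & 6 & 4 & 3 & 9 & 1\\
17 & 11 & 4 & 16 & 1 & 1\\
19 & 9 & 6 & 5 & 6 & 5\\
331 & 110 & 87 & 230 & 144 & 71\\
347 & 5 & 172 & 56 & 277 & 73\\
10531 & 4025 & 912 & 631 & 9127 & 9672\\
\hline
\end{array}
$
\end{center}

The columns of the next table are homomorphisms to $\ZZ/2\ZZ$, with signs written additively.
\begin{itemize}
\item Column $\infty$ is the sign of $\beta_1$.
\item Column $2a$ is the parity of $\ord_2(\beta_1)$, and column $2b$ is the product of Hilbert symbols $(\beta_1,2)_2(\beta_2,-1)_2$. Both vanish on $W_2$.
\item Column $5$ is the quadratic character of $\Nm(\beta)$ in $\QQ_5$.
\item Column $89$ is the quadratic character of $\beta$ at the prime above $89$.
\item Each remaining column $p$ is the quadratic character of $\beta_2$ in $\QQ_p$.
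\end{itemize}
The quadratic characters are only applied to elements of even valuation.

\begin{center}
\captionof{table}{\label{tab:matrix} local conditions on the remaining generators}
$
\begin{array}{|c|ccccc|ccccc|}
\hline
\beta & \infty & 2a & 2b & 5 & 89 & 13 & 17 & 19 & 331 & 347\\
\hline
-1 & 1 & 0 & 1 & 0 & 0 & 0 & 0 & 1 & 1 & 1\\
2 & 0 & 1 & 0 & 0 & 0 & 1 & 0 & 1 & 1 & 1\\
5 & 0 & 0 & 1 & 0 & 0 & 1 & 1 & 0 & 0 & 1\\
171-s & 0 & 1 & 0 & 1 & 1 & 0 & 1 & 1 & 1 & 1\\
89 & 0 & 0 & 0 & 0 & 1 & 1 & 0 & 1 & 0 & 0\\
\hline
2801 & 0 & 0 & 0 & 0 & 0 & 1 & 0 & 1 & 0 & 0\\
5+s & 0 & 1 & 1 & 0 & 0 & 1 & 0 & 1 & 1 & 0\\
159-s & 0 & 1 & 0 & 1 & 1 & 0 & 1 & 0 & 0 & 0\\
221-s & 0 & 0 & 1 & 1 & 1 & 1 & 1 & 1 & 0 & 1\\
\mu & 0 & 0 & 0 & 0 & 1 & 1 & 1 & 1 & 0 & 1\\
\hline
\end{array}
$
\end{center}

\subsection*{Residues for the Cassels--Tate pairing}

Each row of the following table specifies an embedding of $F$ into $\QQ_p$ by the residues of $s$ and $R$. In the last six columns, nonresidues are marked with an asterisk, and entries whose Legendre symbols are not needed are left blank. In the last four rows, $m=153g/R$ has the same residue under the two embeddings at each prime, and every $\theta_j$ is a unit.

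\begin{center}
\captionof{table}{\label{tab:theta} residues for the tangent form $L_1$}
$
\begin{array}{|c|cc|c|ccccc|}
\hline
p & s & R & m & \theta_1 & \theta_2 & \theta_3 & \theta_4 & \theta_5\\
\hline
19 & 9 & 2 & 17 & 3^* & 9 & 10^* & 10^* & 1\\
331 & 110 & -44 & 202 & 109 & 194 & 24 & 129^* & 181^*\\
10531 & 4025 & -319 & 2120^* & -166 & 4384^* & 4516^* & 7534 & 2019\\
\hline
2801 & -51 & -314 & & -161 & 303 & -480^* & 1406^* & 952\\
2801 & 51 & 216 & & 369^* & -125 & 1059^* & 1477 & -813\\
\hline
3399001 & 787801 & -104443 & & -104290 & & 1360678^* & & \\
3399001 & -787801 & 289432 & & 289585^* & & 906839^* & & \\
\hline
\end{array}
$
\end{center}

The final table lists $Z$ and $L_0$ at the chosen local points, with nonresidues marked in the same way.

\begin{center}
\captionof{table}{\label{tab:gauss} residues for the tangent form $L_0$}
$
\begin{array}{|c|ccc|cc|}
\hline
 & \multicolumn{3}{c|}{\eta=\eps} & \multicolumn{2}{c|}{\eta=\eps e}\\
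p & Z_0 & Z & L_0 & Z & L_0\\
\hline
19 & 4+16i & 15+16i & 6 & 3+7i & 2^*\\
331 & -24-94i & 64+135i & 194 & 226+94i & 225\\
10531 & 2232+2441i & 1491+999i & 7418^* & -1030+4925i & -1031^*\\
\hline
\end{array}
$
\end{center}

\begin{thebibliography}{CDLL22}

\bibitem[Ang24]{Ang24}
David Kurniadi Angdinata.
\newblock L-values of elliptic curves twisted by cubic characters.
\newblock arXiv preprint, 2024.

\bibitem[Cas62]{Cas62}
J.~W.~S. Cassels.
\newblock Arithmetic on curves of genus 1. IV. Proof of the Hauptvermutung.
\newblock {\em Journal f\"ur die Reine und Angewandte Mathematik}, 211:95--112, 1962.

\bibitem[Cas98]{Cas98}
J.~W.~S. Cassels.
\newblock Second descents for elliptic curves.
\newblock {\em Journal f\"ur die Reine und Angewandte Mathematik}, 494:101--127, 1998.

\bibitem[CDLL22]{CDLL22}
Antoine Comeau-Lapointe, Chantal David, Matilde Lal\'in, and Wanlin Li.
\newblock On the vanishing of twisted $L$-functions of elliptic curves over rational function fields.
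\newblock arXiv:2207.00197, 2022.

\bibitem[DFK07]{DFK07}
Chantal David, Jack Fearnley, and Hershy Kisilevsky.
\newblock Vanishing of $L$-functions of elliptic curves over number fields.
\newblock In {\em Ranks of elliptic curves and random matrix theory}, volume 341 of {\em London Mathematical Society Lecture Note Series}, pages 247--259. Cambridge University Press, 2007.

\bibitem[Fal83]{Fal83}
Gerd Faltings.
\newblock Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
\newblock {\em Inventiones Mathematicae}, 73(3):349--366, 1983.

\bibitem[FKK12]{FKK12}
Jack Fearnley, Hershy Kisilevsky, and Masato Kuwata.
\newblock Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves.
\newblock {\em Journal of the London Mathematical Society}, 86(2):539--557, 2012.

\bibitem[FSS10]{FSS10}
Tom Fisher, Edward Schaefer, and Michael Stoll.
\newblock The yoga of the Cassels--Tate pairing.
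\newblock {\em LMS Journal of Computation and Mathematics}, 13:451--460, 2010.

\bibitem[IL13]{IL13}
Bo-Hae Im and Michael Larsen.
\newblock Infinite rank of elliptic curves over $\mathbb{Q}^{\mathrm{ab}}$.
\newblock {\em Acta Arithmetica}, 158(1):49--59, 2013.

\bibitem[Kas14]{Kas14}
Neeraj Kashyap.
\newblock Ranks of elliptic curves over cyclic cubic, quartic, and sextic extensions.
\newblock arXiv:1401.8179, 2014.

\bibitem[Kat04]{Kat04}
Kazuya Kato.
\newblock $p$-adic Hodge theory and values of zeta functions of modular forms.
\newblock {\em Ast\'erisque}, 295:117--290, 2004.

\bibitem[KN22]{KN22}
Hershy Kisilevsky and Jungbae Nam.
\newblock Small algebraic central values of twists of elliptic $L$-functions.
\newblock arXiv:2001.03547, 2022.

\bibitem[MR23]{MR23}
Barry Mazur and Karl Rubin.
\newblock Arithmetic conjectures suggested by the statistical behavior of modular symbols.
\newblock {\em Experimental Mathematics}, 32(4):657--672, 2023.
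\newblock arXiv:1910.12798.

\bibitem[OAI26a]{OAI26a}
OpenAI.
\newblock A pointwise 2-converse for elliptic curves with rational two-torsion.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem[OAI26b]{OAI26b}
OpenAI.
\newblock The Selmer converse for elliptic curves at every prime.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem[RS07]{RS07}
Karl Rubin and Alice Silverberg.
\newblock Twists of elliptic curves of rank at least four.
\newblock In {\em Ranks of elliptic curves and random matrix theory}, volume 341 of {\em London Mathematical Society Lecture Note Series}, pages 177--188. Cambridge University Press, 2007.

\end{thebibliography}

\end{document}
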